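\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\B}{\mathbb B}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\res}{{\restriction}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\ro}{\operatorname{ro}}
\newcommand{\SATP}{\operatorname{SATP}}
\newcommand{\bv}[1]{[\![#1]\!]}

\begin{document}
\title[Special Aronszajn trees at consecutive cardinals]{Layered algebras and special Aronszajn trees at consecutive cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

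\begin{abstract}
From a supercompact cardinal we obtain a model of GCH in which all $\aleph_1$-Aronszajn trees and all $\aleph_2$-Aronszajn trees are special (Theorem \ref{main}). Thus GCH allows two consecutive successor cardinals without Souslin trees. The proof combines two iteration theorems: (1) a version of Jensen's ccc iteration that needs no square principle; and (2) an iteration that specializes all names for $\aleph_2$-Aronszajn trees in a given ccc algebra and adds no $\omega_1$-sequences. The second uses layering and rests on the absorption of reflected posets into a collapse.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{special Aronszajn tree property} $\SATP(\lambda^+)$ says that $\lambda^+$-Aronszajn trees exist and that each is a union of $\lambda$ antichains. It implies that there are no $\lambda^+$-Souslin trees. The starting point of the subject under GCH is:

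\begin{theorem}[Jensen; see \cite{DJ}]
If ZFC is consistent, then so is $\mathrm{GCH}+\SATP(\aleph_1)$.
\end{theorem}

Laver and Shelah \cite{LS} obtained $\mathrm{CH}+\SATP(\aleph_2)$ from a weakly compact cardinal. Golshani and Hayut \cite{GH} obtained $\SATP(\aleph_1)+\SATP(\aleph_2)$, and even SATP at every successor of a regular cardinal. GCH fails in all these models. A preprint of Asper\'o and Golshani \cite{AG}, which we do not use, states the consistency of $\mathrm{GCH}+\SATP(\aleph_2)$ from a weakly compact cardinal. Large cardinals are needed: by Rinot \cite{Rin}, if GCH holds and there are no $\aleph_2$-Souslin trees, then $\aleph_2$ is weakly compact in $L$.

Can SATP hold at two \emph{consecutive} successor cardinals under GCH? This is Problem 2 of the list \cite{Prob}, which notes that a positive answer would settle a well-known question of Shelah. We give a positive answer.

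\begin{theorem}\label{main}
If GCH holds and $\kappa$ is supercompact, then some generic extension satisfies $\mathrm{GCH}$, $\kappa=\aleph_2$, $\SATP(\aleph_1)$ and $\SATP(\aleph_2)$.
\end{theorem}

The two cardinals cannot simply be treated one after the other. A countably closed collapse adds $\diamondsuit$, and with it an $\aleph_1$-Souslin tree. In the other direction, under GCH even one Cohen subset of $\omega_1$ adds an $\aleph_2$-Souslin tree \cite{BR}. We therefore make the last step of the construction ccc, and anticipate it at $\aleph_2$, as is done in \cite{GH}. Jensen's iteration is ccc, but it uses $\square_{\omega_1}$, which under GCH gives an $\aleph_2$-Souslin tree. So both halves need new arguments. See Section \ref{prelim} for the terminology in the next two theorems.

\begin{theorem}\label{lower}
If $\kappa$ is inaccessible, then some collapse of $\kappa$ forces that there is a Souslin algebra of size $\kappa$ which forces $\SATP(\aleph_1)$.
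\end{theorem}

\begin{theorem}\label{upper}
Assume GCH, let $\kappa$ be supercompact, and let $G$ be generic for a collapse of $\kappa$. In $V[G]$ let $\B$ be \textbf{any} ccc complete Boolean algebra of size at most $\kappa$. Then in $V[G]$ there is a $\kappa^+$-cc poset $\Q$ of size $\kappa^+$ which adds no $\omega_1$-sequences, such that $\Q\times\B$ forces $\SATP(\aleph_2)$.
\end{theorem}

The proof of Theorem \ref{upper} has three points of contact with Cox's treatment \cite{Cox} of Kunen's universal collapse \cite{Kun}. The first uses a notion from there, and the other two resemble arguments there.
\begin{itemize}
\item Small elementary submodels cut out regular suborders (layering). This lets us reflect $\B$-names for branches.
\item The collapse absorbs a generic filter for a reflected copy of the next forcing, and the image of this filter yields a master condition.
\item Reducts survive inverse limits when they are coherent and conservative, so that work on early coordinates does not disturb later ones.
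\end{itemize}
The new difficulty is that our iterands are not $\omega_2$-closed. The absorbed filter has a lower bound only if it avoids certain branches, and these branches are added by the collapse itself. The use of promises, and of towers of models, goes back to Shelah's work on not adding reals (\cite[Chapter V]{Sh}, \cite{AS}).

Section \ref{prelim} fixes notation. Section \ref{souslin} proves Theorem \ref{lower}. Section \ref{iteration} defines $\Q$, Section \ref{absorb} proves the absorption theorem, and Section \ref{master} constructs master conditions and proves Theorem \ref{upper}. Section \ref{apps} deduces Theorem \ref{main} and a corollary about Martin's Axiom.

\section{Preliminaries}\label{prelim}

Stronger conditions are smaller, and $\chi$ is always a sufficiently large regular cardinal. The poset $\Col(\omega_1,\lambda)$ consists of the countable sequences from $\lambda$. For inaccessible $\kappa$, a \emph{collapse of $\kappa$} is a countable support product
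\[
\PP=\prod_{\alpha<\kappa}\Col(\omega_1,\lambda_\alpha),
\]
where the $\lambda_\alpha$ are uncountable cardinals with $\alpha\le\lambda_\alpha<\kappa$. It is $\sigma$-closed and $\kappa$-cc, makes $\kappa$ into $\aleph_2$, and preserves GCH. If $G$ is generic, then $G_\alpha$ is its restriction to $\alpha$, and $g_\alpha:\omega_1\to\lambda_\alpha$ is its $\alpha$-th function.

\begin{fact}\label{facts}\leavevmode
\begin{enumerate}
\item $\sigma$-closed forcing preserves the ccc, stationary sets $S\subseteq\omega_1$, and $\diamondsuit(S)$-sequences. The poset $\Col(\omega_1,\lambda)$ forces $\diamondsuit(S)$ for each stationary $S\subseteq\omega_1$ of the ground model.
\item If $\lambda^\omega=\lambda$ and $\mathbb S$ is $\sigma$-closed of size at most $\lambda$, then $\mathbb S\times\Col(\omega_1,\lambda)$ is equivalent to $\Col(\omega_1,\lambda)$ (see \cite{Cum}).
\item (Kurepa) A tree of height $\omega_2$ with countable levels has a cofinal branch.
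\item (\cite{BMR}) Among uncountably many pairwise disjoint finite subsets of an $\aleph_1$-Aronszajn tree there are two such that every node of one is incomparable with every node of the other.
\end{enumerate}
\end{fact}

\subsection{Boolean algebras}
A \emph{partition} is a maximal antichain. A \emph{Souslin algebra} is a ccc complete Boolean algebra in which any countably many partitions have a common refinement; atoms are allowed. Such an algebra adds no reals. In a $\sigma$-closed extension a ccc complete algebra remains ccc and complete, and has no new partitions. So Souslin algebras remain Souslin algebras there.

Let $\B$ be a complete subalgebra of $\B'$. The \emph{projection} $b\res\B$ of $b\in\B'$ is the least element of $\B$ above $b$. A partition $A'$ of $\B'$ \emph{lies over} a partition $A$ of $\B$ if $A=\{b\res\B\mid b\in A'\}$. Given a chain $\langle\B_\eta\rangle$ of complete subalgebras, a \emph{frame} on a set $w$ of indices is a sequence $\langle A_\eta\mid\eta\in w\rangle$, with $A_\eta$ a partition of $\B_\eta$, in which each term lies over the earlier ones.

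The form of layering that we need is the following.

\begin{lemma}\label{layer}
If $\B\in M\prec H_\chi$ is a ccc complete algebra and $M$ is closed under countable sequences, then $\B\cap M$ is a complete subalgebra of $\B$.
\end{lemma}
\begin{proof}
The supremum of a subset of $\B\cap M$ is the supremum of a countable subset, and that subset belongs to $M$.
\end{proof}

\subsection{Tuples in Aronszajn trees}
A \emph{tuple} is a nonempty finite sequence of nodes from one level. The next lemma is standard; compare \cite{AS}.

\begin{lemma}\label{tuples}
Let $\Gamma$ be an uncountable set of $n$-tuples in an $\aleph_1$-Aronszajn tree, closed under restriction to levels above some $\alpha_0$. There are a club $D$ and a set $\Gamma'\subseteq\Gamma$ meeting every level in $D$, such that each tuple in $\Gamma'$ has infinitely many pairwise disjoint extensions in $\Gamma'$ on every higher level in $D$.
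\end{lemma}
\begin{proof}
Let $\Gamma''$ consist of the tuples above level $\alpha_0$ that have extensions in $\Gamma$ on all higher levels. Since levels are countable, $\Gamma''$ meets every level above $\alpha_0$, and its members have extensions in $\Gamma''$ on all higher levels. Given $v\in\Gamma''$, choose one such extension on each level. By Fact \ref{facts}(4) and $\omega_1\to(\omega_1,\omega)^2$, infinitely many of them are pairwise entrywise incomparable. So $v$ has infinitely many pairwise disjoint extensions in $\Gamma''$ on all sufficiently high levels. Restrict $\Gamma''$ to a club of closure points.
\end{proof}

\subsection{Reflections}\label{refl}
Let $\kappa$ be supercompact and $\PP$ a collapse of $\kappa$. A \emph{reflection} is an elementary embedding $\pi:H_{\bar\chi}\to H_\chi$ in $V$ such that $\bar\chi<\kappa$ is regular, $\PP\in\operatorname{ran}\pi$, and the critical point $\delta$ of $\pi$ is sent to $\kappa$. By Magidor \cite{Mag}, every element of $H_\chi$ is in the range of a reflection.

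A reflection lifts to $\pi:H_{\bar\chi}^{V[G_\delta]}\to H_\chi^{V[G]}$. We write $M_\pi$ for the range of the lifted map. In $V[G]$ the model $M_\pi$ has size $\omega_1$, contains $\omega_1$, and is closed under countable sequences. Moreover $M_\pi\cap H_\kappa=H_\delta^{V[G_\delta]}$.

\section{Souslin algebras without squares}\label{souslin}

We follow the outline of Jensen's iteration \cite{DJ}, with Souslin trees added generically in place of his use of $\square_{\omega_1}$.

A \emph{scaffold} is a countable tree with a top level, whose nodes carry some extra data. We use two posets of scaffolds, ordered by end-extension. Each adds a tree $\Sigma$ of height $\omega_1$ in which every node has successors on all higher levels. We force with $\Sigma$, higher nodes being stronger. If every dense open subset of $\Sigma$ contains a level, then $\ro(\Sigma)$ is a Souslin algebra, and each of its partitions is refined by a level.

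\subsection{Limits of countable cofinality}
Let $\cf\xi=\omega$ and let $\langle\B_\eta\mid\eta<\xi\rangle$ be a chain of Souslin algebras, each a complete subalgebra of the later ones. Assume:
\begin{equation}\label{frames}
\parbox{.85\textwidth}{for every countable $w\subseteq\xi$, every sequence $\langle P_\eta\mid\eta\in w\rangle$ of partitions $P_\eta\subseteq\B_\eta$ is refined by a frame on $w$.}
\end{equation}

A nontrivial condition in $\mathbb L$ consists of an increasing cofinal sequence $\langle\eta_n\rangle$ in $\xi$, which extensions do not change, and a scaffold. Each node $x$ carries a \emph{thread} $\langle x_n\mid n<\omega\rangle$, where $0\ne x_n\in\B_{\eta_n}$ and $x_{n+1}\res\B_{\eta_n}=x_n$. We require:
\begin{itemize}
\item on each level, for each $n$, the set of all $x_n$ is a partition;
\item for each $x$, $n$ and each higher level, $x_n$ is the sum of the $x'_n$ with $x'$ above $x$ on that level.
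\end{itemize}
In particular, a countable set of threads through a frame on $\langle\eta_n\rangle$ is a condition with one level, provided that every element of the frame lies on one of the threads.

\begin{lemma}\label{limit}\leavevmode
\begin{enumerate}
\item Let $\langle\sigma_k\rangle$ be a descending $\omega$-sequence of nontrivial conditions, and let the frame $\langle A_{\eta_n}\rangle$ refine all partitions occurring in them. Then there is a lower bound with a new top level whose partitions are the $A_{\eta_n}$. In particular $\mathbb L$ is $\sigma$-closed.
\item $\mathbb L$ forces that every dense open subset of $\Sigma$ contains a level, that each $\B_\eta$ is a complete subalgebra of $\ro(\Sigma)$, and that each level of $\Sigma$ lies over its partitions.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Consider a triple $(x,n,y)$ with $y\in A_{\eta_n}$ and $y\le x_n$. Put $x^0=x$ and $y^0=y$. Given $x^j$ and $y^j\le x^j_{n+j}$, choose $x^{j+1}$ at or above $x^j$ with $y^j\le x^{j+1}_{n+j}$, in such a way that the levels of the $x^j$ become cofinal. Then choose $y^{j+1}\in A_{\eta_{n+j+1}}$ below the nonzero element $y^j\wedge x^{j+1}_{n+j+1}$. The $y^j$ determine a thread below all the $x^j$. Put a node carrying this thread on top of the branch, and do so for every triple.

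(2) By (1) and \eqref{frames}, every partition of $\B_{\eta_n}$ is refined by one occurring in $\Sigma$. Hence $x\mapsto x_n$ is a forcing projection from $\Sigma$ to $\B_{\eta_n}$. This gives the last two assertions.

Let $\sigma$ force that $\dot D$ is dense open. Take a countable $N\prec H_\chi$ containing everything relevant, and a frame refining all partitions in $N$. Suppose $\sigma'\le\sigma$ is in $N$, and $(x,n,y)$ is a triple with $x$ in $\sigma'$. Consider the elements $x'_n$, where $x'$ is a node above $x$ in some $\sigma''\le\sigma'$ which forces $x'\in\dot D$. They are dense below $x_n$, so $N$ contains a maximal antichain of them. Thus there are such $\sigma'',x'\in N$ with $y\le x'_n$.

Build a descending sequence in $N$ that treats every triple in this way. Then apply (1), sending each branch through the corresponding $x'$. The top level is forced into $\dot D$.
\end{proof}

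\subsection{Specializing one tree}
Let $\B$ be a Souslin algebra and $\dot U$ a name for an $\aleph_1$-Aronszajn tree with levels $\{\alpha\}\times\omega$. In this subsection $\mathbf Q$ is the set of rationals.

Work first in $V^\B$. A \emph{pledge} is a triple $(\Gamma',D,\vec q)$, where $\Gamma'$ and $D$ are as in the conclusion of Lemma \ref{tuples} and $\vec q\in\mathbf Q^n$. A \emph{label} of height $\alpha$ is a pair $(f,\Psi)$, where $f:U_\alpha\to\mathbf Q$ and $\Psi$ is a countable set of pledges. For each of these pledges we require that $\alpha\in D$ and that some $\vec u\in\Gamma'$ on level $\alpha$ has $f(u_i)<q_i$ for all $i$. A label $(f',\Psi')$ of height $\beta>\alpha$ \emph{extends} $(f,\Psi)$ if $\Psi\subseteq\Psi'$ and $f(u\res\alpha)<f'(u)$ for all $u\in U_\beta$.

Suppose $\beta>\alpha$ lies in the clubs of all pledges in $\Psi$, and $h$ is a finite partial function from $U_\beta$ to $\mathbf Q$ with $f(u\res\alpha)<h(u)$ on its domain. Then there is an extension of height $\beta$ with $f'<h$ on $\dom h$. To see this, choose for the pledges pairwise disjoint tuples on level $\beta$, disjoint from $\dom h$, which extend their witnesses on level $\alpha$. In the same way one can add a new pledge whose club contains $\beta$, provided that its tuples extend a tuple on level $\alpha$ where $f<\vec q$.

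Return to $V$. A condition in $\mathbb S(\dot U)$ is a scaffold, with levels indexed by a closed countable subset of $\omega_1$, together with a club $E$. A node $x$ on level $\alpha$ carries some $b_x\in\B\setminus\{0\}$ and a name $(f_x,\Psi_x)$ forced by $b_x$ to be a label of height $\alpha$. We require:
\begin{itemize}
\item on each level the set of all $b_x$ is a partition;
\item if $x'$ is above $x$, then $b_{x'}\le b_x$, and $b_{x'}$ forces that the label of $x'$ extends that of $x$;
\item $b_x$ forces that $E$ is contained in the club of each pledge in $\Psi_x$;
\item (fullness) if $x$ is on level $\alpha$, $\beta$ is a higher level, and $h$ is a finite partial function from $\{\beta\}\times\omega$ to $\mathbf Q$, then
\[
b_x\wedge\bv{\forall u\in\dom h\ f_x(u\res\alpha)<h(u)}\ \le\ \sum_{x'}b_{x'}\wedge\bv{\forall u\in\dom h\ f_{x'}(u)<h(u)},
\]
where $x'$ ranges over the nodes above $x$ on level $\beta$.
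\end{itemize}
An extension adds levels from $E$ only, and may shrink $E$. By the previous paragraph we can add any higher level from $E$, with any partition that refines the top one.

\begin{lemma}\label{succ}\leavevmode
\begin{enumerate}
\item Let $\langle\sigma_k\rangle$ be a descending sequence whose heights increase to $\delta$. Let $A$ be a partition that refines all partitions occurring in it, and whose elements decide $\dot U\res\delta$ and every $f_x$. Then there is a lower bound whose top level is $\delta$ and has partition $A$. In particular $\mathbb S(\dot U)$ is $\sigma$-closed.
\item $\mathbb S(\dot U)$ forces that every dense open subset of $\Sigma$ contains a level, that $\B$ is a complete subalgebra of $\ro(\Sigma)$, that each level lies over its partition, and that $\Sigma$ specializes $\dot U$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix $b\in A$. A \emph{potential node} is a set that some nonzero $b^*\le b$ forces to be the set of predecessors of a node on level $\delta$. There are countably many, and they are cofinal branches of the tree $U\res\delta$ decided by $b$. A \emph{target} is a finite function $H$ from potential nodes to $\mathbf Q$. A node $x$ on level $\alpha$ \emph{fits} $H$ if $b\le b_x$ and $f_x(u(\alpha))<H(u)$ for all $u\in\dom H$; here $u(\alpha)$ is the element of $u$ on level $\alpha$. By fullness, a node that fits $H$ has successors that fit $H$ on all higher levels.

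Let $A^*$ be a partition of $b$ that decides $\dot U\res(\delta+1)$ and decides, up to level $\delta$, all terms of an enumeration of each $\Psi_x$. Given $x$ fitting $H$, build a cofinal chain $x=x^0,x^1,\dots$ and targets $H=H_0\subseteq H_1\subseteq\cdots$, with $x^j$ fitting $H_j$, which meet the following countably many demands.
\begin{itemize}
\item Each potential node enters the domain of some $H_j$.
\item For each $b^*\in A^*$ and each pledge of each $x^k$, as decided by $b^*$, some tuple of that pledge on level $\delta$ has all its predecessor sets in the domain of some $H_j$, with values below $\vec q$.
\end{itemize}
For the second demand, take the witness for the pledge at the current node. Extend it to the next level, avoiding the finitely many branches in the current target, and then extend it to level $\delta$.

On top of this chain put a node $x'$ with $b_{x'}=b$ and $\Psi_{x'}=\bigcup_j\Psi_{x^j}$. Let $f_{x'}(u)$ be the value of $\bigcup_jH_j$ at the set of predecessors of $u$. Doing this for all $b$, $x$ and $H$ gives fullness.

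(2) The map $x\mapsto b_x$ is a forcing projection. A generic branch gives a strictly increasing rational function on a club of levels of $U$, so $U$ becomes special.

Let $\dot D$ name a dense open set. Take a countable $N\prec H_\chi$ containing everything relevant, put $\delta=N\cap\omega_1$, and let $A$ refine all partitions in $N$. As in Lemma \ref{limit}, it is enough to prove the following. Let $\sigma\in N$, let $b\in A$, and let $x$ be a node on the top level $\alpha$ of $\sigma$ which fits a nonempty target $H$ for $b$. Then some $\sigma'\le\sigma$ in $N$ has a node $x'$ above $x$ which fits $H$ and is forced into $\dot D$.

Suppose not. Let $u_1,\dots,u_n$ list $\dom H$, and put $q_i=H(u_i)$. In $V^\B$, consider tuples $\vec v$ extending $\langle u_i(\alpha)\rangle_i$. Call $\vec v$ \emph{bad} if there are no $\sigma'\le\sigma$ and $x'$ above $x$ in $\sigma'$ such that
\begin{itemize}
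\item $\sigma'$ forces $x'\in\dot D$, and $b_{x'}$ is in the generic filter;
\item the level $\alpha'$ of $x'$ is at most that of $\vec v$, and $f_{x'}(v_i\res\alpha')<q_i$ for all $i$.
\end{itemize}
The set of bad tuples has a name in $N$ and is closed under restriction to levels above $\alpha$. For $\alpha<\beta<\delta$, the value $\bv{\langle u_i(\beta)\rangle_i\text{ is not bad}}$ is a countable sum of values given by witnesses in $N$. By our supposition, $b$ lies below none of them. So $b$ forces all these tuples to be bad. Since $\B$ is ccc and $A$ refines the partitions in $N$, it follows that $b$ forces that there are uncountably many bad tuples.

By Lemma \ref{tuples}, $b$ forces that there is a pledge consisting of bad tuples, with bounds $\vec q$. Extend $\sigma$ by one level so that some node $x_1$ above $x$ has $b_{x_1}\le b$ and carries this pledge. Extend again, forcing some $x'$ above $x_1$ into $\dot D$. Then $b_{x'}$ forces that $f_{x'}<\vec q$ on a bad tuple, a contradiction.
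\end{proof}

\subsection{Proof of Theorem \ref{lower}}
Define a countable support iteration $\langle\PP_\xi\mid\xi\le\kappa\rangle$ whose $\xi$-th iterand is $\mathbb S_\xi\times\Col(\omega_1,\lambda_\xi)$. Here $\lambda_\xi=\lambda_\xi^\omega<\kappa$ exceeds $\xi$, $|\PP_\xi|$ and $|\mathbb S_\xi|$. The poset $\mathbb S_\xi$ adds an algebra $\B_\xi$ as follows.
\begin{itemize}
\item $\B_0=\{0,1\}$ and $\mathbb S_0$ is trivial.
\item If $\xi=\eta+1$, then $\mathbb S_\xi=\mathbb S(\dot U)$ for a $\B_\eta$-name $\dot U$ supplied by bookkeeping.
\item If $\cf\xi=\omega$, then $\mathbb S_\xi=\mathbb L$.
\item If $\cf\xi>\omega$, then $\mathbb S_\xi$ is trivial and $\B_\xi=\bigcup_{\eta<\xi}\B_\eta$.
\end{itemize}
We show by induction on $\xi\le\kappa$ that $\PP_\xi$ forces \eqref{frames}, and that it forces $\bigcup_{\eta<\xi}\B_\eta$ to be ccc when $\cf\xi>\omega$. In the latter case the union is a Souslin algebra, so the definition makes sense.

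Let $N\prec H_\chi$ be countable, containing the iteration, $\xi$, and any given condition and names. Below the given condition take a descending sequence $\langle p_k\rangle$ in $N$ that meets all dense sets in $N$. We define a lower bound $p$ by recursion on the coordinates. Along with it we define names for a frame $\langle A_\eta\mid\eta\in N\cap\xi\rangle$ such that $A_\eta$ refines all partitions of $\B_\eta$ in $N[G]$. Put $A_0=\{1\}$.

Suppose $\eta\in N$ is a successor or has cofinality $\omega$. Lemmas \ref{succ} and \ref{limit} give a lower bound for the $p_k(\eta)$ whose top level $A_\eta$ lies over the partitions chosen earlier. By genericity of $\langle p_k\rangle$, each partition of $\B_\eta$ in $N[G]$ is refined by a lower level, and hence by $A_\eta$.

Suppose $\eta\in N$, $\eta\le\xi$ and $\cf\eta>\omega$. The ordinal $\eta'=\sup(N\cap\eta)$ has cofinality $\omega$, and no $p_k$ uses the coordinate $\eta'$. Choose $\langle\eta_n\rangle$ cofinal in $N\cap\eta$. Let $y\in A_{\eta_n}$, and let $D\in N[G]$ be dense open in $\B_\eta$. The projections of the members of $D$ are dense in $\B_{\eta_n}$. So some $x\in D\cap N[G]$ has $y\le x\res\B_{\eta_n}$. For large $n'$ there is then $y'\in A_{\eta_{n'}}$ below $x\wedge y$.

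Repeating this step, we find a thread through $y$ that passes below a member of $D\cap N[G]$ for every such $D$. This can be done in the extension by $\PP_{\eta'}$, since the sets $D\cap N[G]$ are determined there by $\langle p_k\rangle$. Let the $\mathbb L$-component of $p(\eta')$ be a one-level condition made of such threads, one through each element of the frame. Let $A_\eta$ be this level.

This completes the recursion and proves \eqref{frames}. If $\cf\xi>\omega$ and $P\in N[G]$ is a maximal antichain of $\B_\xi$, then each element of $A_\xi$ lies below a member of $P\cap N[G]$. Hence $P$ is countable.

By Fact \ref{facts}(2), the $\xi$-th iterand is equivalent to $\Col(\omega_1,\lambda_\xi)$, which is computed correctly in $V$. So $\PP_\kappa$ is equivalent to a collapse of $\kappa$. The algebra $\B_\kappa$ is Souslin and has size $\kappa$. By the chain conditions, each $\B_\kappa$-name for an $\aleph_1$-Aronszajn tree appears at a stage below $\kappa$, and the usual bookkeeping ensures that it is specialized. \qed

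\section{The iteration at $\aleph_2$}\label{iteration}

In this section and the next we work in a model $W$ of GCH. Put $\kappa=\omega_2$ and $\Lambda=\{\gamma<\kappa\mid\cf\gamma=\omega_1\}$. Fix a ccc complete algebra $\B$ of size at most $\kappa$. For each $\gamma\in\Lambda$ fix a continuous increasing cofinal sequence $\langle\gamma(i)\mid i<\omega_1\rangle$, and a stationary set $S_\gamma\subseteq\omega_1$ of limit ordinals such that $\diamondsuit(S_\gamma)$ holds.

By a \emph{tree} we now mean a $\B$-name $T$ for a $\kappa$-Aronszajn tree with levels $\{\alpha\}\times\omega_1$. Write $y\lhd x$ if $\bv{y\le_Tx}\ne0$. By the ccc, a node has only countably many $\lhd$-predecessors on each level.

A \emph{stem} is a function $s$ into $\omega_1$ whose domain is a bounded subset of $\Lambda$, closed under suprema of cofinality $\omega_1$. For $\alpha\in\dom s$, the \emph{color} of the node $(\alpha,\nu)$ is $s(\alpha)+\nu$. So only countably many nodes on level $\alpha$ have color below a given $i<\omega_1$. We call $\alpha$ \emph{$i$-safe} for a set $u$ of nodes if no node of color less than $i$ on level $\alpha$ is $\lhd$-below a member of $u$.

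A \emph{promise} is a function $Y$ that assigns to each $\gamma\in\Lambda$ and $i<\omega_1$ a countable set $Y(\gamma,i)$ of nodes on level $\gamma$. A stem $s$ \emph{keeps $Y$ at $\gamma$} if, for all but nonstationarily many $i\in S_\gamma$, every $\alpha\in\dom s\cap(\gamma(i),\gamma)$ is $i$-safe for $Y(\gamma,i)$.

\begin{definition}
$\A(T)$ consists of the triples $(s,E,\mathcal Y)$, where $s$ is a stem, $E\subseteq\kappa$ is a club, and $\mathcal Y$ is a set of at most $\omega_1$ promises. Put $(s',E',\mathcal Y')\le(s,E,\mathcal Y)$ if $s'$ end-extends $s$, $E'\subseteq E$, $\mathcal Y'\supseteq\mathcal Y$, and for every $\gamma\in\dom s'\setminus\dom s$ we have that $\gamma\in E$ and that $s'$ keeps every $Y\in\mathcal Y$ at $\gamma$.
\end{definition}

Countable descending sequences have greatest lower bounds, obtained by taking unions of stems. Conditions with the same stem have a common extension with that stem. The union of the generic stems has unbounded domain.

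\begin{lemma}\label{special}
In any extension that preserves $\omega_1$ and $\kappa$ and contains generic filters for $\A(T)$ and $\B$, the tree named by $T$ is special.
\end{lemma}
\begin{proof}
Let $s$ be the generic function. The promise $Y(\gamma,i)=\{\gamma\}\times i$ is kept at all points of a tail $L$ of $\dom s$. Suppose a node $x$ had $\omega_1$ many predecessors of one color on levels in $L$. Let $\gamma$ be the supremum of the first $\omega_1$ of these levels. Then $x\res\gamma$ contradicts the promise at $\gamma$. So each color class is a union of $\omega_1$ antichains, and there is a map $a$ from $T\res L$ to $\omega_1$ that is injective on chains.

Let $C$ be the closure of $L$. For $x$ on a level in $C\setminus L$, which has cofinality $\omega$, choose $i(x)<\omega_1$ such that cofinally many predecessors $y$ of $x$ have $a(y)<i(x)$. Each value of $i(x)$ is taken only countably often along a chain. So $T\res C$ is a union of $\omega_1$ antichains. The same follows for $T$, because each gap of $C$ contains at most $\omega_1$ levels.
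\end{proof}

We consider iterations $\langle\Q_\eta\mid\eta\le\xi\rangle$ with supports of size at most $\omega_1$, whose $\zeta$-th iterand is $\A_\zeta=\A(T_\zeta)$ for a $\Q_\zeta$-name $T_\zeta$ for a tree. Countable descending sequences again have greatest lower bounds, and generic filters are closed under them. For a generic $H$ we write $H_\zeta$ for its restriction, $H(\zeta)$ for its $\zeta$-th component, $s_\zeta$ for the generic function there, and $C_\zeta$ for the closure of $\dom s_\zeta$. As usual, $q\in H$ if and only if $q(\zeta)\in H(\zeta)$ for every $\zeta$.

Call $q$ \emph{determined} if $q\res\zeta$ decides the stem of $q(\zeta)$ for every $\zeta$. Two determined conditions with the same stems have a common extension with those stems. If $\Q_\eta$ adds no $\omega_1$-sequences, then the determined conditions are dense: take an $\omega$-sequence in which each term decides all stems of the previous one.

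\section{Absorbing the iteration into a collapse}\label{absorb}

Fix $\xi<\kappa^+$ and an iteration as above. Assume that $\Q_\eta$ adds no $\omega_1$-sequences for $\eta<\xi$. We make no such assumption about $\Q_\xi$. We shall extract a $\Q_\xi$-generic filter from a collapse, in such a way that it avoids prescribed branches added by that collapse.

A \emph{strand} of a tree $T$ is a $\B$-name $Z$ for a downward closed subset of $T$, possibly empty, which has countable levels and in which every node has successors on all higher levels. Its \emph{shadow} is $\{y\mid\bv{y\in Z}\ne0\}$, which also has countable levels. A countable union of strands is a strand.

\subsection{The construction}\label{constr}
A \emph{proposal} is a pair $(q,d)$, where $q\in\Q_\xi$ and $d$ is a function from a bounded subset of $\Lambda$ to $\omega_1$. Let $\C$ be a countable support product of posets of the form $\Col(\omega_1,\lambda)$, over a well-ordered index set. Using surjections fixed in $W$, we give some factors special roles.
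\begin{itemize}
\item The first factor adds a function. Let $S$ be the set of limit ordinals at which it vanishes.
\item The second factor adds a \emph{list}, with repetitions, of a set of ordinals that includes $\xi$.
\item For each $\zeta<\xi$ a later factor, the \emph{$\zeta$-th source}, adds an $\omega_1$-sequence of proposals. The sources occur in increasing order.
\end{itemize}
Let $\C_\zeta$ be the product of the factors before the $\zeta$-th source, and let $\C_\xi=\C$. We write $p\res\zeta$ for the restriction of $p$ to $\C_\zeta$.

Say that $\zeta'$ \emph{covers} $\zeta$ if $\zeta'\le\zeta$ and $\zeta'$ is listed before every member of $(\zeta',\zeta]$. Each $\zeta$ is covered by only countably many ordinals. If $\zeta'$ covers $\zeta$, then it covers every ordinal between them.

Fix $q^0\in\Q_\xi$, a countable set $w^0\subseteq\xi$, an ordinal $m<\omega_1$, and arbitrary $\C_\zeta$-names $z_{\zeta,k,n}$ for $\zeta<\xi$, $k<\omega_1$, $n<\omega$. By recursion we define $\C_\zeta$-names $F_\zeta$ for filters on $\Q_\zeta$.

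Suppose $F_\zeta$ is generic over $W$, and use it to evaluate $\Q_\zeta$-names. Let $Z_{\zeta,i}$ be the union of those $z_{\zeta,k,n}$, with $k\le i$ and $k\in S\cup\{0\}$, that are strands of $T_\zeta$. Note that
\begin{equation}\label{cont}
Z_{\zeta,i}=\bigcup_{k<i}Z_{\zeta,k}\quad\text{for limit } i\notin S.
\end{equation}
A proposal $(q,d)$ \emph{passes test $i$} at $\zeta$ if the shadow of $Z_{\zeta,i}$ contains no node $(\alpha,\nu)$ with $\alpha\in\dom d$ and $d(\alpha)+\nu<m+i$.

The \emph{$\zeta$-th column} is the following descending sequence in $\A_\zeta$. It starts at $q^0(\zeta)$ and takes greatest lower bounds at limits.
\begin{enumerate}
\item If $\zeta\notin w^0$, go through the ordinals $\zeta'$ that cover $\zeta$, in increasing order. Let $(q,d)$ be entry $0$ of the $\zeta'$-th source. Move to $q(\zeta)$ if it extends the current condition.
\item Then, for $0<i<\omega_1$, let $(q,d)$ be entry $i$ of the $\zeta$-th source. Move to $q(\zeta)$ if the proposal passes test $i$, $q(\zeta)$ extends the current condition, and the new part of its stem is contained in $d$.
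\end{enumerate}

For $p\in\C_\eta$ let $w_p$ be the set of $\zeta<\eta$ whose source is nonempty in $p$. Call $p$ \emph{settled} if
\begin{itemize}
\item $w^0\cap\eta\subseteq w_p$;
\item $p$ lists each $\zeta\in w_p$, and every ordinal covering such a $\zeta$ is in $w_p$;
\item $p$ decides the outcome of the test for each entry in (2) that it specifies.
\end{itemize}
For each $\zeta<\eta$, a settled $p$ specifies an initial segment of the proposals considered in column $\zeta$. Let $q_p(\zeta)$ be the $\Q_\zeta$-name for the condition reached after this segment, with the test outcomes decided by $p$. This defines $q_p\in\Q_\eta$. Let $F_\eta$ be the filter generated by the $q_p$, for settled $p$ in the generic filter on $\C_\eta$.

\begin{theorem}\label{core}
$\C$ forces that $F_\xi$ is $\Q_\xi$-generic over $W$.
\end{theorem}

The proof is by induction on $\xi$ and fills the rest of this section. Assume that $F_\eta$ is forced to be generic for all $\eta<\xi$.

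\subsection{Coherence and conservativity}
The settled conditions are dense, and closed under unions of countable descending sequences. The map $p\mapsto q_p$ preserves order and the greatest lower bounds of such sequences. It is coherent: $q_{p\res\zeta}=q_p\res\zeta$. The next lemma shows that it is also conservative.

\begin{lemma}\label{cons}
Let $p\in\C_\eta$ be settled.
\begin{enumerate}
\item Suppose $\zeta\in w_p$ or $\zeta=\sup\{\zeta'+1\mid\zeta'\in w_p\}$. If $r\le p\res\zeta$ is settled, then $r\cup p$ is settled, and $q_{r\cup p}$ agrees with $q_p$ from $\zeta$ on.
\item Suppose $q\le q_p$, and for each $\zeta\in w_p$ the condition $q\res\zeta$ forces that $q(\zeta)$ and $q_p(\zeta)$ have the same stem. Then $q_{p'}\le q$ for some settled $p'\le p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) An ordinal below $\zeta$ that covers an ordinal $\ge\zeta$ also covers a member of $w_p$. So it is already in $w_p$.

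(2) Let $u$ be the countable set listed by $p$. Append to the list the least element of each maximal interval of $\eta\setminus u$. For each listed $\zeta\in\eta\setminus w_p$, let $(q,\emptyset)$ be entry $0$ of its source. Every $\zeta\in\eta\setminus w_p$ is covered by one of these ordinals. For $\zeta\in w_p$, append $(q,\emptyset)$ to its source; this passes the test. The result $p'$ is settled, and $q_{p'}\res\zeta\le q\res\zeta$ by induction on $\zeta$.
\end{proof}

\subsection{Following a generic filter}
Fix a settled $p^0\in\C$. We must show that for every dense open $D\subseteq\Q_\xi$ there is a settled $p'\le p^0$ with $q_{p'}\in D$. We do so by choosing promises which guarantee that $p^0$ can follow the generic stems to any height.

Take $X\prec H_\chi$ of size $\kappa$ and closed under $\omega_1$-sequences, with $\kappa\subseteq X$, containing $p^0$ and all the data above. Write $X$ as the union of a continuous chain $\langle X_\alpha\mid\alpha<\kappa\rangle$ of elementary submodels of size $\omega_1$. We arrange that $X_0$ contains the data and includes $\omega_1$, and that $X_\alpha^\omega\subseteq X_{\alpha+1}$. Then $X_\alpha$ is countably closed for $\alpha\in\Lambda$.

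For $\gamma\in\Lambda$, use $\diamondsuit(S_\gamma)$ to fix conditions $x^\gamma_i\in\C$, $i\in S_\gamma$, with the following property. In any $\sigma$-closed extension, every continuous descending $\omega_1$-sequence in $\C\cap X_\gamma$ has $i$-th term $x^\gamma_i$ for stationarily many $i\in S_\gamma$.

We shall define, by recursion on $\zeta<\xi$, a club $E_\zeta$ and a promise $Y_\zeta$ in $W[H_\zeta]$. Let $H$ be $\Q_\eta$-generic and let $p\in\C_\eta\cap X$ be settled. For $\zeta\in w_p$, let $\nu_p(\zeta)$ be the least point of $\dom s_\zeta$ outside the domain of the stem of $q_p(\zeta)$.

\begin{definition}
The condition $p$ is \emph{alive at $\zeta$} if $q_p(\zeta)\in H(\zeta)$ and, in case $\zeta\in w_p$,
\[
(s,E_\zeta,\{Y_\zeta\})\in H(\zeta)\qquad\text{and}\qquad p\res\zeta\in X_{\nu_p(\zeta)},
\]
where $s$ is the stem of $q_p(\zeta)$. It is \emph{alive} if it is alive at every $\zeta<\eta$.
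\end{definition}

If almost all terms of a descending $\omega$-sequence are alive at $\zeta$, then so is its union.

A settled $r\in\C_\zeta$ \emph{reads} $(\gamma,i)$ if $q_r$ decides the name $T_\zeta$ up to and including level $\gamma$, and $r$ decides level $\gamma$ of $Z_{\zeta,i}$. Such conditions are dense, because $F_\zeta$ is generic and $\Q_\zeta$ adds no $\omega_1$-sequences. If such an $r$ is alive, then it forces that $F_\zeta$ and $H_\zeta$ give the same tree up to level $\gamma$.

For $\zeta\in w_p$, the \emph{catch-up proposal} for $p$ at $\zeta$ to $\gamma$ is the pair $(q,d)$ defined as follows. The only nontrivial coordinate of $q$ is $\zeta$, and $q(\zeta)$ is $q_p(\zeta)$ with its stem replaced by $s_\zeta\res(\gamma+1)$. The function $d$ is the part of $s_\zeta\res(\gamma+1)$ beyond the old stem. This proposal belongs to $X$.

We now define $Y_\zeta$. Fix $\gamma\in\Lambda$ and $i\in S_\gamma$. Let $x$ be $x^\gamma_i$ with its first factor extended by ones through position $i$. By recursion on $\zeta$ we try to define $r_\zeta=r^{\gamma,i}_\zeta$ in $W[H_\zeta]$ and $\hat r_\zeta$ in $W[H_{\zeta+1}]$.
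\begin{itemize}
\item Let $r_\zeta$ be an alive condition in $\C_\zeta$ that reads $(\gamma,i)$ and extends both $x\res\zeta$ and all $\hat r_{\zeta'}$ with $\zeta'\in w_x\cap\zeta$.
\item For $\zeta\in w_x$, let $\hat r_\zeta$ consist of $r_\zeta$ together with the $\zeta$-th source of $x$, lengthened by the catch-up proposal for $x$ at $\zeta$ to $\gamma$.
\end{itemize}
If $r_\zeta$ exists, let $Y_\zeta(\gamma,i)$ be level $\gamma$ of the shadow of $Z_{\zeta,i}$, as decided by $r_\zeta$. Otherwise let $Y_\zeta(\gamma,i)=\emptyset$.

Finally, in $W[H_\zeta]$ expand $(X,\in)$ by predicates for aliveness in $\C_\zeta$, the functions $\nu_p$, the sequence $\langle C_{\zeta'}\mid\zeta'<\zeta\rangle$, the tree $T_\zeta$, and the map $(\gamma,i)\mapsto r_\zeta^{\gamma,i}$. Let $E_\zeta$ be a club of $\alpha$ such that $X_\alpha\cap\kappa=\alpha$ and $X_\alpha$ is elementary in this structure. Such a club exists because $\Q_\zeta$ preserves $\kappa$.

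\begin{lemma}\label{follow}
For all $\eta\le\xi$:
\begin{enumerate}
\item[(A)] In $W[H_\eta]$, if $p\in\C_\eta$ is alive and $\beta<\kappa$, then some alive $p'\le p$ has all values of $\nu_{p'}$ above $\beta$.
\item[(B)] If $q\in\Q_\eta$ forces that $p$ is alive, then $q_{p'}\le q$ for some settled $p'\le p$.
\item[(C)] If $\eta<\xi$ and $D\in X$ is a dense open set of settled conditions in $\C_\eta$, then in $W[H_\eta]$ every alive condition has an alive extension in $D$.
\end{enumerate}
\end{lemma}

Theorem \ref{core} follows from this lemma. For a settled $p\in X$, let $q_p^+$ be obtained from $q_p$ as follows: at each $\zeta\in w_p$ add the promise $Y_\zeta$, and intersect the club with $E_\zeta\setminus\alpha$, where $p\in X_\alpha$. Then $q_p^+$ has the same stems as $q_p$, and it forces that $p$ is alive. Now extend $q_{p^0}^+$ into the given dense open set and apply (B).

\begin{proof}[Proof of Lemma \ref{follow}]
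We argue by induction on $\eta$.

\smallskip
\emph{(A) implies (B).} Take a generic $H$ containing $q$. Build descending sequences of alive $p_n\le p$ and of $q_n\le q,q_{p_n}$ in $H$. By (A) we can arrange that, for all $\zeta\in w_{p_n}$, the condition $q_{n+1}$ forces the stem of $q_n(\zeta)$ to be an initial segment of the stem of $q_{p_{n+1}}(\zeta)$. Both sequences lie in $W$. Their greatest lower bounds satisfy the hypothesis of Lemma \ref{cons}(2).

\smallskip
\emph{(B) implies (C).} Let $q$ force that $p$ is alive, and take $p'$ from (B). Since $F_\eta$ is generic and $\Q_\eta$ adds no $\omega_1$-sequences, an $\omega$-step construction gives $p''\le p'$ in $D$ with $q_{p''}$ determined. Its sequence of stems is in $X$. By elementarity, there is $p^*\le p$ in $D\cap X$ such that $q_{p^*}$ is determined and has the same stems. A common extension of $q_{p''}$ and $q_{p^*}^+$ lies below $q$ and forces that $p^*$ is alive.

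\smallskip
\emph{Proof of (A).} Work in $W[H_\eta]$. By Lemma \ref{cons}(1) and the induction hypothesis, we may assume that $w=w_p$ is nonempty and $\eta=\sup\{\zeta+1\mid\zeta\in w\}$.

Let $p'$ be alive, $\zeta\in w_{p'}$ and $\alpha=\nu_{p'}(\zeta)$. Then $C_\zeta\setminus\alpha\subseteq E_\zeta$. By elementarity, for $\zeta'\in w_{p'}\cap\zeta$,
\begin{equation}\label{nest}
\nu_{p'}(\zeta')<\alpha\qquad\text{and}\qquad C_\zeta\setminus\alpha\subseteq C_{\zeta'}.
\end{equation}
If $r\le p'\res\zeta$ is alive and belongs to $X_\alpha$, then $r\cup p'$ is alive, by Lemma \ref{cons}(1) and \eqref{nest}. We call this a \emph{local move} at $\zeta$. By (A) for $\zeta$ and elementarity, a local move at $\zeta$ can raise all values of $\nu$ above any given $\beta<\alpha$.

Say that an alive $r\in\C_\zeta$ \emph{excludes} a node $y$ from $Z_{\zeta,k}$ if no alive extension of $r$ forces $y$ into the shadow of $Z_{\zeta,k}$.

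\begin{claim}\label{exclude}
Let $\zeta<\eta$, $\alpha\in E_\zeta\cap\Lambda$ and $k<\omega_1$. Every alive $r\in\C_\zeta\cap X_\alpha$ has an alive extension in $X_\alpha$ that excludes from $Z=Z_{\zeta,k}$ any countably many given nodes of level at least $\alpha$.
\end{claim}
\begin{proof}
It suffices to treat one node $y$. For a node $z$, let $e_r(z)$ be the meet in $\B$ of all values $e$ such that some alive extension of $r$ forces $\bv{z\in Z}=e$. Regard $e_r$ as a $\B$-name in $W[H_\zeta]$ for a set of nodes. By (C) for $\zeta$, every alive extension of $r$ extends to an alive condition that reads any given pair $(\gamma,k)$. Hence $e_r$ names a downward closed subset of $T_\zeta$ with countable levels.

By Fact \ref{facts}(3) and the ccc, $e_r$ vanishes on some level $\beta$. For each $z$ on that level, countably many of the values $e$ already have meet $0$. By elementarity we can take $\beta<\alpha$, and find the countably many witnessing extensions in $X_\alpha$.

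Now let $b\ne0$. Strengthen $b$ so that it forces $y\res\beta=z$ for some $z$. One of the witnesses $r'\in X_\alpha$ forces $\bv{z\in Z}=e$ for an $e$ with $b-e\ne0$. Put $b'=b-e$. Since $Z$ is downward closed, no alive extension of $r'$ forces $\bv{y\in Z}$ to be compatible with $b'$.

Repeat this step, descending in $X_\alpha$ and keeping the elements $b'$ pairwise disjoint. By the ccc they form a partition after countably many steps. The union of the conditions chosen excludes $y$.
\end{proof}

From now on we consider only alive extensions $p'$ of $p$. Put $C=\bigcap_{\zeta\in w}C_\zeta$ and $\nu(p')=\sup\operatorname{ran}\nu_{p'}$. The set $C$ is closed and unbounded in $\kappa$, and $\nu(p')\in C$ by \eqref{nest}. For $\gamma\in C$, let $\gamma^+$ be the next point of $C$ and let $\gamma^*$ be the next limit point of $C$. If all terms of a countable descending sequence have $\nu\le\gamma$, then its union has $\nu\le\gamma^+$.

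After one more local move, (A) follows from the next claim.

\begin{claim}
If $\gamma\in C$ and $\nu(p')\le\gamma$, then some alive $p''\le p'$ has $\gamma<\nu(p'')<\gamma^*$.
\end{claim}
\begin{proof}
We use induction on $\gamma$.

\emph{Case 1: $\nu(p')=\gamma$ and $w$ has a largest element $\zeta$.} Let $\ell$ be the length of the $\zeta$-th source in $p'$. By Claim \ref{exclude}, extend $p'\res\zeta$ in $X_\gamma$ so as to exclude from $Z_{\zeta,\ell}$ all nodes of color less than $m+\ell$ on level $\gamma$. Extend further, in $X_{\gamma^+}$, to an alive condition that reads $(\gamma,\ell)$. It forces that the catch-up proposal to $\gamma$ passes test $\ell$. Append this proposal. The result is alive and has $\nu=\gamma^+$.

\emph{Case 2: $\nu(p')=\gamma$ and $w$ has no largest element.} Then $\cf\gamma=\omega$. Make local moves along a cofinal $\omega$-sequence in $w$, raising all values of $\nu$ towards $\gamma$. In the union, the stem at each active coordinate $\zeta$ is $s_\zeta\res\gamma$. So the union has $\nu=\gamma^+$.

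\emph{Case 3: $\nu(p')<\gamma$ and $\gamma$ is not a limit point of $C$.} Apply the induction hypothesis to the predecessor of $\gamma$ in $C$. Then use Case 1 or 2 if necessary.

\emph{Case 4: $\nu(p')<\gamma$ and $\gamma$ is a limit point of $C$.} By the induction hypothesis and a local move, we can raise all values of $\nu$ above any given $\beta<\gamma$ while keeping $\nu<\gamma$. If $\cf\gamma=\omega$, take a union as in Case 2.

Suppose $\cf\gamma=\omega_1$. Build a continuous descending sequence $\langle p_k\mid k<\omega_1\rangle$ of alive conditions below $p'$, with $\nu(p_k)<\gamma$, such that:
\begin{itemize}
\item all values of $\nu_{p_{k+1}}$ exceed $\gamma(k)$;
\item for each $\zeta\in w_{p_k}$, the condition $p_{k+1}\res\zeta$ excludes from $Z_{\zeta,k}$ all nodes of color less than $k$ on level $\gamma$.
\end{itemize}
The second clause takes countably many local moves, by Claim \ref{exclude}. The conditions $\bigcup_{\zeta\in w}p_k\res\zeta$ form a continuous descending sequence in $X_\gamma$. So we can choose $i\in S_\gamma$ such that:
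\begin{itemize}
\item $x^\gamma_i=\bigcup_{\zeta\in w}p_i\res\zeta$;
\item $m+i=i$, and the first factor and all sources of $p_i$ have length at most $i$;
\item for all $\zeta\in w_{p_i}$, every $\alpha\in\dom s_\zeta\cap(\gamma(i),\gamma)$ is $i$-safe for $Y_\zeta(\gamma,i)$.
\end{itemize}
The last clause holds for almost all $i\in S_\gamma$. Indeed, aliveness implies that $s_\zeta$ keeps $Y_\zeta$ at $\gamma$ for each $\zeta\in\bigcup_kw_{p_k}$, and we take a diagonal intersection.

Let $\tilde p$ be $p_i$ with its first factor extended by ones through position $i$. It is alive and forces $i\notin S$. We show by induction on $\zeta\in w_{p_i}$ that $r_\zeta=r^{\gamma,i}_\zeta$ exists, and that $\hat r_\zeta\cup\tilde p$ is settled and alive at all coordinates up to and including $\zeta$. If $\zeta=\max w$, we form $\hat r_\zeta$ using the source of $p_i$.

The union of $\tilde p\res\zeta$ with the earlier $\hat r_{\zeta'}$ is alive, by the inductive assumption and Lemma \ref{cons}(1). So $r_\zeta$ exists, by (C). We check that it forces the catch-up proposal to pass its test. The old stem contains $s_\zeta\res(\gamma(i)+1)$, and the test has index at most $i$. So it suffices that the shadow of $Z_{\zeta,i}$ have no node of color less than $i$ on the levels in $\dom s_\zeta\cap(\gamma(i),\gamma]$.
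\begin{itemize}
\item On level $\gamma$ this holds by \eqref{cont}, (C), and the exclusions made along the sequence.
\item On a lower level, every node of the shadow is $\lhd$-below a node of the shadow on level $\gamma$, because $Z_{\zeta,i}$ is a strand. That node is in $Y_\zeta(\gamma,i)$, so the choice of $i$ applies.
\end{itemize}
Let $\alpha$ be the next point of $C_\zeta$ after $\gamma$. Then $\alpha\in E_\zeta$, and therefore $r_\zeta\in X_\alpha$. So $\hat r_\zeta\cup\tilde p$ is alive at $\zeta$, which completes the induction.

Let $p''$ be the union of $\tilde p$ and all the $\hat r_\zeta$. It is alive, and $\nu(p'')>\gamma$. Each ordinal $\alpha$ above is at most $\gamma^+$, so the stems at the coordinates in $w_{p''}$ have domains contained in $\gamma^+$. Hence $\nu(p'')\le\gamma^{++}<\gamma^*$.
\end{proof}
This proves Lemma \ref{follow}, and with it Theorem \ref{core}.
\end{proof}

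\section{Master conditions}\label{master}

We now prove Theorem \ref{upper}. Work in $V[G]$, and let $S_\gamma$ be the set of limit $i$ with $g_\gamma(i)=0$. By Fact \ref{facts}(1), $\diamondsuit(S_\gamma)$ holds in $V[G_\delta]$ whenever $\gamma+1<\delta\le\kappa$.

Define an iteration $\langle\Q_\xi\mid\xi\le\kappa^+\rangle$ as in Section \ref{iteration}. At stage $\xi$, let $T_\xi$ be the object supplied by a bookkeeping function if that object is a tree. Otherwise let it be a fixed special $\kappa$-Aronszajn tree, which exists by CH. We prove by induction on $\xi<\kappa^+$ that $\Q_\xi$ adds no $\omega_1$-sequences, so that the definition makes sense. We fix $\PP$-names for these objects, and all inductive statements are understood to be forced by $\PP$.

A \emph{reflection for $\xi$} is a reflection whose range contains $\xi$ and the names for the iteration up to $\xi$ and for its parameters. We mark preimages under it with a bar. If its critical point is $\delta$, then $W=V[G_\delta]$ and $\bar\Q_{\bar\xi}$ satisfy the hypotheses of Section \ref{absorb}.

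\subsection{Operators}
An \emph{operator} $\Phi$ on an interval $[h_0,h]\subseteq\kappa$ consists of a set $J\subseteq\kappa^+$ of size at most $\omega_1$ and, for each $\eta\in J$, a $\Q_\eta$-name for a function $\Phi_\eta$. The arguments of $\Phi_\eta$ are a condition $a\in\A_\eta$, a countable set $u$ of nodes on level $h$, and an ordinal $m<\omega_1$. Its value $a'\le a$ satisfies:
\begin{itemize}
\item either $a'=a$, or the domain of the stem of $a'$ has its supremum in $[h_0,h]$;
\item every new point of that domain is $m$-safe for $u$.
\end{itemize}
For $\eta\notin J$, let $\Phi_\eta$ return $a$. We also allow $u$ to contain nodes above level $h$; these are replaced by their $\lhd$-predecessors on level $h$. Safety for the replacements implies safety for $u$.

A \emph{request} is a pair $\rho=(\langle u_\eta\rangle,m)$ of such arguments in which only countably many $u_\eta$ are nonempty. We write $\Phi(q,\rho)$ for the condition with coordinates $\Phi_\eta(q(\eta),u_\eta,m)$. Since the iteration is $\sigma$-closed, every request computed in a generic extension lies in $V[G]$.

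\begin{theorem}\label{operator}
Suppose $\xi<\kappa^+$ and $\pi$ is a reflection for $\xi$ with critical point $\delta$. There is an operator $\Psi$ on an interval $[\delta,h]$, with $J\subseteq\xi$, such that for all $q\in\Q_\xi\cap M_\pi$ and all requests $\rho$,
\[
\Psi(q,\rho)\Vdash\pi^{-1}[\dot H]\text{ is }\bar\Q_{\bar\xi}\text{-generic over }V[G_\delta].
\]
If $\rho$ mentions no nodes, then $\Psi(q,\rho)$ forces $\pi^{-1}[\dot H]$ to equal a fixed filter in $V[G]$.
\end{theorem}

The last assertion implies that $\Q_\xi$ adds no $\omega_1$-sequences. Indeed, given $q$ and $\omega_1$ many dense sets, put them into $M_\pi$. Then $\Psi(q,\rho)\le q$ forces a specified member of each dense set into $\dot H$.

So we prove Theorem \ref{operator} by induction on $\xi$, assuming that $\Q_\eta$ adds no $\omega_1$-sequences for $\eta<\xi$. Put $W=V[G_\delta]$ and $\eta_\zeta=\pi(\zeta)$ for $\zeta<\bar\xi$.

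The plan is to apply Theorem \ref{core} in $W$, with strands that come from the nodes on level $\delta$. Those nodes depend on the earlier coordinates of $H$. We use a tower of further reflections to confine the strands for coordinate $\eta_\zeta$ to a model over which the $\zeta$-th source is generic.

\subsection{The tower}
By recursion on $\zeta\le\bar\xi$ we define the following objects.
\begin{enumerate}
\item For $\zeta_0<\zeta$, a composite operator $\Psi^{[\zeta_0,\zeta)}$.
\item If $\zeta<\bar\xi$, a reflection $\pi_\zeta$ for $\eta_\zeta$ whose range contains $\pi$ and a name for the sequence of all objects defined so far. Let $\delta_\zeta$ be its critical point, and put $M_\zeta=M_{\pi_\zeta}$.
\item If $\zeta<\bar\xi$, an operator $\Psi^\zeta$ given by the induction hypothesis for $\pi_\zeta$, and a name $\Phi_{\eta_\zeta}$ for one coordinate of an operator $\Phi$ on $[\delta,\delta]$.
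\end{enumerate}
We carry out the recursion in $V$, on names, so that $\langle\delta_\zeta\mid\zeta<\bar\xi\rangle\in V$. The intervals of the $\Psi^\zeta$ are disjoint and increasing.

\smallskip
\emph{The composites.} Let $\Psi^{[\zeta,\zeta+1)}=\Psi^\zeta$. For $\zeta_0<\zeta$, let $\Psi^{[\zeta_0,\zeta+1)}$ apply $\Psi^{[\zeta_0,\zeta)}$ and then $\Psi^\zeta$, with the same $u$ and $m$.

For limit $\zeta$, fix a continuous increasing sequence $\langle\zeta^k\mid k<\cf\zeta\rangle$ cofinal in $\zeta$, with $\zeta^0=\zeta_0$. In each coordinate apply the operators $\Psi^{[\zeta^k,\zeta^{k+1})}$ in turn, taking greatest lower bounds at countable limits. This gives a descending sequence $\langle a_k\rangle$. If $\cf\zeta=\omega$, use the given $u$ and $m$ throughout, and return the greatest lower bound.

Suppose $\cf\zeta=\omega_1$, and let $\gamma\in\Lambda$ be the supremum of the intervals involved. Write the set of coordinates involved as an increasing union of countable sets $J_k$. In each coordinate, use bookkeeping to list in order type $\omega_1$ all promises that occur in the $a_k$. At stage $k$ use $m+k$ in place of $m$. In the coordinates of $J_k$, also add to $u$ the sets $Y(\gamma,k')$, for all $k'\le k$ and all promises $Y$ listed by stage $k$. So each stage uses a single request.

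If $\langle a_k\rangle$ is eventually constant, return its final value. Otherwise the domains of the stems are cofinal in $\gamma$, and for club many $k$ the stem of $a_k$ has domain contained in $\gamma(k)+1$. The added requests then ensure that the union of the stems keeps all the promises at $\gamma$. Return the lower bound whose stem is this union together with the pair $(\gamma,m)$.

\begin{lemma}\label{tower}
Suppose $q\res\eta_\zeta\in M_\zeta$ for all $\zeta\ge\zeta_0$, and $H$ is a generic filter containing $\Psi^{[\zeta_0,\zeta_1)}(q,\rho)$. Then $\pi_\zeta^{-1}[H_{\eta_\zeta}]$ is generic over $V[G_{\delta_\zeta}]$ for all $\zeta\in[\zeta_0,\zeta_1)$.
\end{lemma}
\begin{proof}
We use induction on $\zeta_1$. First note the following. If an operator belongs to $M_\zeta$, then so does every request on its level and its set of coordinates, because $M_\zeta$ is countably closed and includes $\omega_1$. Hence applying $\Psi^{[\zeta_0,\zeta')}$ turns a condition that satisfies the hypothesis from $\zeta_0$ on into one that satisfies it from $\zeta'$ on. Greatest lower bounds of countable descending sequences also preserve the hypothesis.

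Now evaluate, using $H$, the requests made in the definition of the composite. Each intermediate stage becomes the value of a condition in $H$ that satisfies the hypothesis from that stage on. At successor steps, apply Theorem \ref{operator} for $\pi_\zeta$. At limit steps, apply the induction hypothesis to each block.
\end{proof}

\emph{The operator $\Phi$.} Let $\C$ be the part of $\PP$ from coordinate $\delta$ up to $\sup_\zeta(\delta_\zeta+2)$. The first factor is coordinate $\delta$, so $S=S_\delta$. The list is coordinate $\delta+1$, and the $\zeta$-th source is coordinate $\delta_\zeta+1$.

Use $g_{\delta_\zeta}$ to enumerate $H_{\delta_\zeta}^{V[G_{\delta_\zeta}]}$ as $\langle y_j\mid j<\omega_1\rangle$. For $k>0$, let $\langle z_{\zeta,k,n}\mid n<\omega\rangle$ enumerate the union of the sets $y_j(k)$, taken over those $j<k$ for which $y_j$ is an $\omega_1$-sequence of countable sets. These definitions give $\C_\zeta$-names in $W$.

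Put $\eta=\eta_\zeta$ and work in $V[G][H_\eta]$. Suppose that $F=\pi^{-1}[H_\eta]$ is generic over $W$, and lift $\pi$ accordingly. By Lemma \ref{layer}, $\pi[\bar\B]$ is a complete subalgebra of $\B$. For a node $x$ on level $\delta$ of $T_\eta$, define a $\bar\B$-name $e_x$ by
\[
\bv{y\in e_x}=\pi^{-1}\bigl(\bv{y<_{T_\eta}x}\res\pi[\bar\B]\bigr)\qquad(y\in\delta\times\omega_1).
\]
The order of $T_\eta$ below level $\delta$ has its Boolean values in $\pi[\bar\B]$. It follows that $e_x$ is a strand of $\bar T_\zeta$. Its shadow is the set of $y\lhd x$ below level $\delta$.

Given $a=\pi(\bar a)$, $u$ and $m$, form the $\zeta$-th column of Section \ref{constr}, starting at $\bar a$ and evaluating names by $F$. Let the $z_{\zeta,0,n}$ enumerate $\{e_x\mid x\in u\}$, and omit part (1) exactly when $u\ne\emptyset$.

Form a triple from the union of the stems in the column together with $(\delta,m)$, the intersection of the $\pi$-images of the clubs, and the union of the $\pi$-images of the sets of promises. If this triple is a lower bound for the $\pi$-image of the column, let it be $\Phi_\eta(a,u,m)$. In every other case, including when $F$ is not generic or $a$ is not in the range of $\pi$, return $a$. The tests ensure that the new points below $\delta$ are $m$-safe for $u$. The point $\delta$ is $m$-safe because its value is $m$.

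\subsection{Proof of Theorem \ref{operator}}
Let $\Psi$ apply $\Phi$ and then $\Psi^{[0,\bar\xi)}$. Let $H$ be a generic filter containing $\Psi(q,\rho)$, where $q\in M_\pi$. Evaluate $\rho$ on level $\delta$, obtaining a request $\rho'=(\langle u_\eta\rangle,m)$.

We have $\Phi(q,\rho')\res\eta_\zeta\in M_\zeta$ for every $\zeta$. So by Lemma \ref{tower}, $M_\zeta[H_{\eta_\zeta}]\cap V[G]=M_\zeta$ for every $\zeta$. Since $\Q_{\eta_\zeta}$ adds no $\omega_1$-sequences, we conclude:
\begin{equation}\label{confined}
\parbox{.85\textwidth}{every element of $M_\zeta[H_{\eta_\zeta}]$ of hereditary size at most $\omega_1$ belongs to $H_{\delta_\zeta}^{V[G_{\delta_\zeta}]}$.}
\end{equation}
In particular this applies to the names $e_x$ for $x\in u_{\eta_\zeta}$, whenever they are defined.

Choose $\C_\zeta$-names $z_{\zeta,0,n}$ for these objects, and use the empty name where they are undefined or absent. Only countably many choices are nontrivial, so the whole system of names lies in $W$. Put $q^0=\pi^{-1}(q)$ and $w^0=\{\zeta\mid u_{\eta_\zeta}\ne\emptyset\}$. By Theorem \ref{core}, the resulting filters $F_\zeta\in V[G]$, for $\zeta\le\bar\xi$, are generic over $W$.

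We show by induction on $\zeta$ that $H(\eta_\zeta)$ contains the $\pi$-image of the $\zeta$-th column. Put $\eta=\eta_\zeta$. The inductive assumption gives $\pi[F_\zeta]\subseteq H_\eta$, and so $\pi^{-1}[H_\eta]=F_\zeta$ by genericity. Hence $\Phi_\eta$ uses the true $\zeta$-th column. It remains to check that its triple is a lower bound.

Since $F_{\zeta+1}$ is generic, the domains of the stems are cofinal in $\delta$. The map $\pi$ fixes the stems, and $\delta$ belongs to the image of each club. Promises are kept below $\delta$ by elementarity.

Let $Y$ be the image of a promise that occurs in the column. By \eqref{confined}, the sequence
\[
\bigl\langle\{e_x\mid x\in Y(\delta,i)\}\mid i<\omega_1\bigr\rangle
\]
is $y_j$ for some $j$. So for every $i\in S_\delta$ above $j$, the strand $Z_{\zeta,i}$ includes $e_x$ for all $x\in Y(\delta,i)$. For club many $i$, the stem reached before step $i$ has domain contained in $\delta(i)+1$. All later points pass a test of index at least $i$, and so they are $i$-safe for $Y(\delta,i)$. Thus $Y$ is kept at $\delta$.

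This completes the induction and shows that $\pi^{-1}[H]=F_{\bar\xi}$. If $\rho$ mentions no nodes, then the system of names does not depend on $H$, and neither does $F_{\bar\xi}$. \qed

\subsection{Proof of Theorem \ref{upper}}
Put $\Q=\Q_{\kappa^+}$. Each condition lies in some $\Q_\xi$ with $\xi<\kappa^+$, so the determined conditions are dense. There are only $\kappa$ stems, and $\kappa^{\omega_1}=\kappa$. The $\Delta$-system lemma, applied to the supports, shows that $\Q$ is $\kappa^+$-cc. Counting nice names, we may take $|\Q|=\kappa^+$. By the chain condition every name for a subset of $\kappa$, or for an $\omega_1$-sequence, appears at a bounded stage. So $\Q$ adds no $\omega_1$-sequences.

Consider a $\kappa$-Aronszajn tree in the extension by $\Q\times\B$. By taking $\omega_1$ disjoint copies, we may assume that its levels are $\{\alpha\}\times\omega_1$. In the extension by $\Q$ it has a $\B$-name that is a tree in our sense. This name appears at a bounded stage, and it is a tree at all later stages. So the bookkeeping selects it, and Lemma \ref{special} shows that it is special. The special Aronszajn trees of $V[G]$ remain Aronszajn trees. \qed

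\section{Applications}\label{apps}

\subsection{Proof of Theorem \ref{main}}
Let $G$ be generic for the collapse given by Theorem \ref{lower}, and let $\B\in V[G]$ be the Souslin algebra given there. Let $\Q$ be given by Theorem \ref{upper}, and let $H\times g$ be $\Q\times\B$-generic over $V[G]$. Then $V[G][H][g]$ satisfies $\SATP(\aleph_2)$.

The poset $\Q$ preserves cardinals and GCH, and in $V[G][H]$ the algebra $\B$ is still a Souslin algebra of size $\aleph_2$. So GCH holds in $V[G][H][g]$.

Finally, an $\aleph_1$-Aronszajn tree in $V[G][H][g]$ has a $\B$-name of size $\omega_1$, and this name lies in $V[G]$. So the tree belongs to $V[G][g]$, where it is special. \qed

\subsection{Martin's Axiom}
Theorem \ref{upper} also applies to algebras that add reals.

\begin{corollary}
Relative to a supercompact cardinal, $\SATP(\aleph_2)$ is consistent with Martin's Axiom and $2^{\aleph_0}=2^{\aleph_1}=\aleph_2$.
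\end{corollary}
\begin{proof}
We may assume GCH. In $V[G]$ let $\B$ be the Solovay--Tennenbaum algebra of size $\aleph_2$ that forces $\mathrm{MA}_{\aleph_1}$, and apply Theorem \ref{upper}. The models $V[G][g]$ and $V[G][H][g]$ have the same subsets of $\omega_1$, so the latter also satisfies $\mathrm{MA}_{\aleph_1}$.
\end{proof}

\section{Questions}

We have made no attempt to reduce the large cardinal hypothesis. The known lower bound is a weakly compact cardinal \cite{Rin}.

\begin{question}
Does a weakly compact cardinal suffice for Theorem \ref{main}?
\end{question}

The proof of Lemma \ref{limit} builds threads in $\omega$ steps, and it has no evident analogue one cardinal higher.

\begin{question}
Is GCH consistent with $\SATP(\aleph_2)+\SATP(\aleph_3)$?
\end{question}

\begin{thebibliography}{99}
\bibitem{AS} U. Abraham and S. Shelah, \emph{A $\Delta^2_2$ well-order of the reals and incompactness of $L(Q^{MM})$}, Ann. Pure Appl. Logic 59 (1993), 1--32.
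\bibitem{AG} D. Asper\'o and M. Golshani, \emph{The special Aronszajn tree property at $\aleph_2$ and GCH}, arXiv:1809.07638.
\bibitem{BMR} J. Baumgartner, J. Malitz and W. Reinhardt, \emph{Embedding trees in the rationals}, Proc. Nat. Acad. Sci. U.S.A. 67 (1970), 1748--1753.
\bibitem{BR} A. M. Brodsky and A. Rinot, \emph{More notions of forcing add a Souslin tree}, Notre Dame J. Form. Log. 60 (2019).
\bibitem{Cox} S. D. Cox, \emph{Layered posets and Kunen's universal collapse}, Notre Dame J. Form. Log. 60 (2019).
\bibitem{Cum} J. Cummings, \emph{Iterated forcing and elementary embeddings}, Handbook of Set Theory, Springer, 2010.
\bibitem{DJ} K. J. Devlin and H. Johnsbr\aa ten, \emph{The Souslin problem}, Lecture Notes in Math. 405, Springer, 1974.
\bibitem{GH} M. Golshani and Y. Hayut, \emph{The special Aronszajn tree property}, J. Math. Log. 20 (2020); arXiv:1610.01574.
\bibitem{Kun} K. Kunen, \emph{Saturated ideals}, J. Symbolic Logic 43 (1978), 65--76.
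\bibitem{LS} R. Laver and S. Shelah, \emph{The $\aleph_2$-Souslin hypothesis}, Trans. Amer. Math. Soc. 264 (1981), 411--417.
\bibitem{Mag} M. Magidor, \emph{On the role of supercompact and extendible cardinals in logic}, Israel J. Math. 10 (1971), 147--157.
\bibitem{Prob} \emph{Methods in Higher Forcing Axioms: Problems}, version 2, August 2019, \texttt{karagila.org/mehifox/problems.pdf}.
\bibitem{Rin} A. Rinot, \emph{Higher Souslin trees and the GCH, revisited}, Adv. Math. 311 (2017), 510--531.
\bibitem{Sh} S. Shelah, \emph{Proper and improper forcing}, 2nd ed., Springer, 1998.
\end{thebibliography}

\end{document}
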